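\documentclass[11pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{lemma}[theorem]{\bf Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\G}{\Gamma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\pf}{\noindent{\em Proof: }}
\newcommand{\epf}{\hfill\hbox{\rule{3pt}{6pt}}\\}

\numberwithin{equation}{section}

\begin{document}
\title{{\Large Generalized Hadamard matrices over all finite abelian groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the prime power question for generalized Hadamard matrices.
These are square matrices over a finite group in which the quotient of any two
distinct rows contains every group element equally often. So far they have been
known only over groups of prime power order. We will show that they exist over
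every finite abelian group, and in particular over the cyclic group of order
six. It follows that for every $n\geq 2$ there are symmetric nets with $n$
blocks in a parallel class, antipodal distance-regular $n$-covers of complete
bipartite graphs, and antipodal distance-regular $n$-covers of complete graphs
whose complements are strongly $\ell$-walk-regular for every odd $\ell$. The
proof is constructive, but the matrices are very large. The question remains
open for general nonabelian groups.
\end{abstract}

\section{Introduction}

A graph is strongly $\ell$-walk-regular if the number of walks of length $\ell$
between two vertices is determined by whether they are equal, adjacent, or
nonadjacent. Van Dam and Omidi \cite{DO} introduced these graphs and reduced
their study to connected regular graphs with four eigenvalues. They showed that
such a graph has the property for every odd $\ell$ precisely when its nontrivial
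eigenvalues are of the form $\theta,0,-\theta$. Shi and Sol\'e \cite{SS} and
Kiermaier, Kurz, Sol\'e, Stoll, and Wassermann \cite{KKSSW} later obtained
examples from three-weight codes over finite fields.

A classical source of four-eigenvalue graphs is formed by the antipodal
distance-regular $n$-covers of a complete graph $K_v$ (see \cite{BCN,GH}). As we
will see, the complement of such a cover is strongly walk-regular if and only if
$v=nc_2$. Covers exist for every index $n$, but covers with $v=nc_2$ are, to our
knowledge, known only when $n$ is a prime power. It is natural to ask whether
this restriction is real.

Behind this lies an old problem of design theory. A {\em generalized Hadamard
matrix} over a finite group $G$ is a square matrix $(h_{ij})$ with entries in
$G$ such that, for $i\neq i'$, the list $(h_{ij}h_{i'j}^{-1})_j$ contains every
element of $G$ equally often. For $|G|=2$ these are the ordinary Hadamard
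matrices. Drake \cite{Drake} and Jungnickel \cite{Jung} related them to
symmetric nets and transversal designs, and Klin and Pech \cite{KP} used them to
construct covers with $v=nc_2$. Many constructions are available, and certain
orders have been excluded \cite{Drake,dL84}. However, in all examples that we
know of, $|G|$ is a prime power, and whether this is necessary has been open for
more than forty years (see \cite{dL86,dLF,Horadam}). The same question has been
open for symmetric nets, with or without a group (see \cite{BJL}).

We remark that two weaker objects are known to exist without any prime power
restriction. Butson's matrices \cite{Butson} have $n$-th roots of unity as
entries and orthogonal rows. This is a condition on one character of the cyclic
group, whereas a generalized Hadamard matrix must satisfy it for all nontrivial
characters at once. Generalized conference matrices do satisfy it for all
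nontrivial characters, but they have a zero in each row (see \cite{IK}). The
difficulty is to get rid of these zeros.

In this paper, we will show that there is a generalized Hadamard matrix over
every finite abelian group. This is Theorem \ref{thm:main}. The consequences for
nets, distance-regular graphs, and strongly walk-regular graphs are drawn in
Section \ref{sec:graphs}. The proof has three ingredients. In Section
\ref{sec:pieces}, we split a space into arbitrarily many orthogonal pieces of
one fixed type, each spanned by vectors without zeros. In Section
\ref{sec:anti}, we construct anticommuting weighing matrices over $G$. These
make up for the fact that the negative of a group element need not be a group
element, and they give a sparse orthogonal matrix for a single piece. In Section
\ref{sec:factor}, we show that copies of such a sparse matrix can be arranged so
that every position is filled exactly once.

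Several ideas are borrowed. Assembling a matrix from blocks that act on
orthogonal pieces goes back to the constructions of strongly regular graphs by
Wallis \cite{Wallis} and Fon-Der-Flaass \cite{FDF}. Adding norms by means of
anticommuting matrices is the principle of orthogonal designs \cite{GS}. The
recursion in Section \ref{sec:pieces} is a variant of those of Turyn
\cite{Turyn} and Mukhopadhyay \cite{Mukh} for real matrices, and Section
\ref{sec:factor} follows Wilson's method \cite{W74,W76}. We include proofs of
all these steps.

\section{Notation and some first observations}

Throughout, $G$ is an abelian group of order $n\geq2$, written multiplicatively.
We work over the commutative ring
$$R=\Q[G]\Big/\Big(\sum_{g\in G}g\Big),$$
with the involution $g^*=g^{-1}$. We regard $G$ as a subset of $R$. A sum of
elements of $G$ vanishes in $R$ if and only if every element occurs in it
equally often. For a matrix $X$ over a commutative ring with involution, $X^*$
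is the conjugate transpose, and $X$ is {\em Hermitian} if $X^*=X$. All-ones
matrices are denoted by $J$.

A {\em $G$-matrix} is a matrix with entries in $G\cup\{0\}$. A square $G$-matrix
$W$ with $WW^*=wI$ and $w>0$ is a {\em weighing matrix} of weight $w$. It also
satisfies $W^*W=wI$, and it has $w$ nonzero entries in each row and column. Thus
a generalized Hadamard matrix is a weighing matrix without zeros.

Over any commutative ring with involution, we call two Hermitian matrices $K,K'$
an {\em anticommuting pair} of weight $\nu$ if
$$K^2=K'^2=\nu I \quad\text{and}\quad KK'+K'K=O.$$
Given such a pair, and square matrices $X$ and $X'$ of any orders, we define
$$X\boxplus X'=X\otimes I\otimes\begin{bmatrix}1&0\\0&1\end{bmatrix}\otimes K
+I\otimes X'\otimes\begin{bmatrix}0&1\\1&0\end{bmatrix}\otimes K'.$$
The two terms have disjoint supports. Given at most $2^h$ square matrices
$X_1,X_2,\dots$, we append $1\times1$ zero matrices until there are exactly
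$2^h$, and then combine them in consecutive pairs by $\boxplus$, in $h$ rounds.
We call the result their {\em $h$-fold sum}.

\begin{lemma}\label{lem:sum}
Let the $X_i$ be Hermitian with $X_i^2=\xi_iI$. Then their $h$-fold sum is
Hermitian with square $\nu^h(\sum_i\xi_i)I$. Each of its nonzero entries is an
entry of some $X_i$ multiplied by $h$ entries of $K$ or $K'$.
\end{lemma}

\pf The two terms of $X\boxplus X'$ are Hermitian. They anticommute, because
their first three factors commute and their last factors anticommute. So
$X^2=\xi I$ and $X'^2=\xi'I$ imply $(X\boxplus X')^2=\nu(\xi+\xi')I$. Now use
induction on $h$. \epf

To apply this to a ring element or a square matrix $x$, we will use the
Hermitian matrix
$$\widehat x=\begin{bmatrix}0&x\\x^*&0\end{bmatrix}.$$
For a ring element $x$, it has square $xx^*I$.

\section{Many orthogonal pieces of one type}\label{sec:pieces}

We start with two weighing matrices that together fill all positions. What
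matters is that the ratio of their weights stays fixed while their order grows.

\begin{lemma}\label{lem:AB}
Let $p$ be a prime with $p\equiv-1\pmod n$, and let $j\geq0$. Then there are
weighing matrices $A_j$ and $B_j$ of order $(p^2+1)p^{2j}$, with weights
$p^{2j+2}$ and $p^{2j}$, such that in every position exactly one of them is
nonzero.
\end{lemma}

\pf Label the $p+1$ parallel classes of the affine plane of order $p$ by
elements $g_0,\dots,g_p$ of $G$, using each element equally often. Let $L_i$ be
the $(0,1)$-matrix that records whether two points, possibly equal, are on a
line of class $i$. Then $L_i^2=pL_i$, $L_iL_{i'}=J$ for $i\neq i'$, and
$\sum_iL_i=pI+J$. The matrix $C=\sum_ig_iL_i$ has zero diagonal, and its other
entries are in $G$. It satisfies $CJ=JC=O$ and
$$CC^*=p(pI+J)-(p+1)J=p^2I-J.$$
Let $A_0$ be $C$ bordered by a row and a column of ones, with a zero in the
corner, and let $B_0=I$. These have the required properties. Now put
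$$A_{j+1}=A_j\otimes C+B_j\otimes J,\qquad B_{j+1}=A_j\otimes I.$$
These are again $G$-matrices with complementary supports, $B_{j+1}$ has weight
$p^{2j+2}$, and
$A_{j+1}A_{j+1}^*=p^{2j+2}I\otimes(p^2I-J)+p^{2j}I\otimes p^2J=p^{2j+4}I$. \epf

We will combine $A_j$ and $B_j$ by letting them act on complementary subspaces.
Let $Y$ be a finite abelian group, and extend the involution to the group ring
$R[Y]$ by $y^*=y^{-1}$. An element of $R[Y]$ is {\em full} if all its $|Y|$
coefficients are in $G$. The {\em density} $\delta(\pi)$ of a nonzero idempotent
$\pi=\pi^*\in\Q[Y]$ is its coefficient at the identity, which is a positive
number. We call $\pi$ {\em good} if there is a finite list of full elements $f$,
all satisfying $f\pi=f$, over which the average of $ff^*$ is
$|Y|\pi/\delta(\pi)$.

\begin{lemma}\label{lem:Y}
There are an odd prime $p\equiv-1\pmod n$, a finite abelian group $Y$, and an
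idempotent $\pi\in\Q[Y]$ of density $1/(p^2+1)$, such that $\pi$ and $1-\pi$ are
good.
\end{lemma}

\pf First, let $Y$ be cyclic of order $M$, where $n$ divides $M$, and let
$\eta=\frac1M\sum_yy$. Then $\eta$ is good, by taking $f=M\eta$. For $1-\eta$ we
take all full $f=\sum_y f_yy$ in which every element of $G$ occurs equally
often. These satisfy $f\eta=0$ and $\sum_{y\neq y'}f_yf_{y'}^{-1}=-M$. By
symmetry, the average of $f_yf_{y'}^{-1}$ is $-1/(M-1)$ for all $y\neq y'$. So
the average of $ff^*$ is $M^2(1-\eta)/(M-1)$, and $1-\eta$ is good.

A product of good idempotents of different direct factors of a group is good, by
taking all products of elements of their lists. A sum of orthogonal good
idempotents is good too, by joining their lists in proportion to their
densities. Now let $Y$ be the product of three cyclic groups whose orders
$M_1,M_2,M_3$ are multiples of $n$, with corresponding idempotents
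$\eta_1,\eta_2,\eta_3$. It follows that
$$\pi=\eta_1\eta_2+(1-\eta_1)\eta_3\quad\text{and}\quad
1-\pi=\eta_1(1-\eta_2)+(1-\eta_1)(1-\eta_3)$$
are good. (Here the identity of a factor is good, being $\eta_i+(1-\eta_i)$.)

It remains to choose the numbers. By Dirichlet's theorem there is a prime
$t\equiv-1\pmod{4n^2(n-1)}$, and by quadratic reciprocity $n-1$ is a nonzero
square modulo $t$. So, again by Dirichlet's theorem, there is an odd prime $p$
with $p\equiv-1\pmod n$ and $p^2+1\equiv n\pmod t$. Put
$$M_1=(p^2+1)\frac{t+1}{n},\qquad M_2=n,\qquad M_3=n\,\frac{M_1-1}{t}.$$
These are multiples of $n$, because $n^2$ divides $t+1$ and $M_1\equiv1\pmod t$.
Finally,
$$\delta(\pi)=\frac1{M_1M_2}+\frac{M_1-1}{M_1M_3}=\frac{1+t}{nM_1}=\frac1{p^2+1}.$$
\epf

From now on $p$, $Y$, and $\pi$ are fixed as in this lemma. We call $z\in R[Y]$
{\em admissible} if $z=f'+f/p$ for full elements $f$ and $f'$ with $f\pi=f$ and
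$f'(1-\pi)=f'$. Admissible elements are nonzero, and the set of them is closed
under the involution and under multiplication by elements of $G$ and of $Y$.

\begin{proposition}\label{prop:pieces}
{\rm(i)} There are admissible elements $z_1,\dots,z_s$ such that
$\sum_iz_iz_i^*$ is a positive rational number.

{\rm(ii)} For every $j\geq0$ there is a matrix $\Phi$ over $R[Y]$ of order
$(p^2+1)p^{2j}$ with $\Phi\Phi^*=p^{2j+2}I$, such that for every admissible $z$
all entries of $z\Phi$ are full.
\end{proposition}

\pf Let $f$ and $f'$ run independently through the lists for $\pi$ and $1-\pi$.
Then $zz^*=f'f'^*+ff^*/p^2$ has average
$$|Y|\,\frac{p^2+1}{p^2}\,(1-\pi)+|Y|\,\frac{p^2+1}{p^2}\,\pi=|Y|\,\frac{p^2+1}{p^2},$$
which proves (i). For (ii), take $\Phi=(1-\pi)A_j+p\pi B_j$. Then
$\Phi\Phi^*=p^{2j+2}I$, and $z\Phi=f'A_j+fB_j$. The entries of the latter are
full, because $A_j$ and $B_j$ have complementary supports. \epf

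The columns of $\Phi$ are the pieces mentioned in the introduction. Their number
grows with $j$, but the notion of admissibility does not depend on $j$.

\section{Anticommuting weighing matrices}\label{sec:anti}

Our next aim is an anticommuting pair of $G$-matrices. We first find such a pair
on the nontrivial characters of an auxiliary $2$-group. The trivial character
needs a separate treatment, which rests on the identity $-1=\sum_{g\neq1}g$ in
$R$.

Fix an odd $r$ such that $q=2^r\geq n^2+2$. Let $F$ be the field of order $q$,
with trace $\Tr$ to the field of order two. We write $[t]$, for $t\in F$, for
the basis elements of the group ring $R[F]$ of the additive group of $F$. So
$[t]^*=[t]$ and $[0]=1$. Let $\eps:R[F]\to R$ be the homomorphism given by
$\eps([t])=1$, and let
$$\Lambda=R[F]\Big/\Big(\sum_{t\in F}[t]\Big).$$

\begin{lemma}\label{lem:K}
The matrices $K=([xy])_{x,y\in F}$ and $K'=([xy+x^2+y^2])_{x,y\in F}$ form an
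anticommuting pair of weight $q$ over $\Lambda$.
\end{lemma}

\pf Both are Hermitian. Let $u=x+x'$. The $(x,x')$-entries of $K^2$ and $K'^2$
are $\sum_y[uy]$ and $[u^2]\sum_y[uy]$. In $\Lambda$ these equal $q$ if $u=0$,
and $0$ otherwise. The $(x,x')$-entry of $KK'+K'K$ is
$$[x^2]\,(1+[u^2])\sum_y[y^2+uy].$$
For $u=0$ the last sum vanishes in $\Lambda$. For $u\neq0$, the element $y^2+uy$
runs twice through the subgroup $u^2\ker\Tr$ of index two. This subgroup does
not contain $u^2$, since $\Tr(1)=1$. So the entry is $2\sum_t[t]=0$. \epf

We call $f=\sum_tf_t[t]\in R[F]$ {\em flat} if all $f_t$ are in $G\cup\{0\}$,
and the number of nonzero $f_t$ is its {\em size}. A flat $f$ is {\em balanced}
if $\eps(f)=0$; its size is then a multiple of $n$. For $\lambda\in F^\times$ we
put $f^{(\lambda)}=\sum_tf_t[\lambda t]$.

\begin{lemma}\label{lem:complete}
{\rm(i)} If $b$ is balanced of size $s$, then
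$\sum_{\lambda\in F^\times}b^{(\lambda)}b^{(\lambda)*}=qs$ in $\Lambda$.

{\rm(ii)} If $f$ is flat, its size is a multiple of $n$, and $\eps(f)=\pm n$,
then there is a list of balanced elements $b_i$ such that
$qff^*+\sum_ib_ib_i^*$ is equal in $\Lambda$ to a positive integer multiple of
$qn$.
\end{lemma}

\pf For flat $f$ of size $s$ we have
\begin{equation}\label{eq:ff}
ff^*=s+\sum(g_{tt'}+g_{tt'}^{-1})[t+t'],\qquad
\sum(g_{tt'}+g_{tt'}^{-1})=\eps(f)\eps(f)^*-s,
\end{equation}
where $g_{tt'}=f_tf_{t'}^{-1}$ and the sums are over the unordered pairs of
distinct points in the support of $f$. Because
$\sum_{\lambda\in F^\times}[\lambda u]=-1$ in $\Lambda$ for $u\neq0$, the sum in
(i) equals $(q-1)s+s$.

For (ii), let $\mathcal L$ be the additive subgroup of $\Lambda$ generated by
the elements $bb^*$ with $b$ balanced. We claim that
\begin{equation}\label{eq:lattice}
2(g+g^{-1})([u]-[u'])\in\mathcal L
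\end{equation}
for all $g\in G$ and all distinct nonzero $u,u'\in F$. Indeed, the four points
$u$, $u'$, $0$, and $a=u+u'$ are distinct. Since $q\geq2n+2$, there is a flat
$b_0$ of size $2n-2$, supported outside these points, with $\eps(b_0)=-g-1$. The
four elements $b_{t,t'}=b_0+g[t]+[t']$ with $t\in\{u,u'\}$ and $t'\in\{0,a\}$
are balanced. In the alternating sum of the four products $b_{t,t'}b_{t,t'}^*$,
all terms that do not depend on both $t$ and $t'$ cancel. What is left is
$(g+g^{-1})([u]-[u+a]-[u']+[u'+a])$, which proves the claim.

Fix $u\neq0$. By \eqref{eq:ff} and \eqref{eq:lattice}, every flat $f$ of size
$s$ satisfies
$$2ff^*\equiv2s+2\big(\eps(f)\eps(f)^*-s\big)[u]\pmod{\mathcal L}.$$
For a balanced element of size $n$ this says that $2n[u]\equiv2n$. For $f$ as in
(ii), the integer $n^2-s$ is a multiple of $n$, and we get $2ff^*\equiv2n^2$.
Hence $qff^*+\sum_bm_b\,bb^*=qn^2$ for certain integers $m_b$. Adding suitable
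multiples of the identities in (i) makes all $m_b$ nonnegative, and adds a
nonnegative multiple of $qn$ to the right-hand side. \epf

Let $\alpha$ and $\beta$ be commuting indeterminates, fixed by the involution
and by $\eps$. A square matrix $X$ over $R[F][\alpha,\beta]$ is {\em flat} if
each entry is of the form $f\alpha$ or $f\beta$ with $f$ flat, and {\em
balanced} if moreover $\eps(X)=O$. We say that it has {\em norm} $\xi$ if
$XX^*=\xi I$ over $\Lambda[\alpha,\beta]$.

\begin{lemma}\label{lem:Z}
There are positive integers $k$ and $e$, and a set $\Omega$ whose size is a
power of two, for which the following matrices exist:

{\rm(i)} a balanced matrix $Z$, indexed by $\Omega$, of norm
$n^2q^k(\alpha^2+\beta^2)$;

{\rm(ii)} for each $\gamma\in\{\alpha,-\alpha,\beta,-\beta\}$, a flat matrix
$Z_\gamma$, indexed by $\Omega\times F^e$, of norm
$n^2q^{k+2e}(\alpha^2+\beta^2)$, with $\eps(Z_\gamma)=n\gamma\,I\otimes J$.
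\end{lemma}

\pf We form $h$-fold sums over $R[F][\alpha,\beta]$, using $K$ and $K'$ from
Lemma \ref{lem:K}, and we compute their norms by applying Lemma \ref{lem:sum}
over $\Lambda[\alpha,\beta]$. Such sums of flat matrices are flat, and such sums
of balanced matrices are balanced. All orders below are powers of two.

Fix a balanced $b$ of size $n$. For each $i\geq0$, the $q-1$ Hermitian matrices
$\widehat{b^{(\lambda)}\alpha}\otimes K^{\otimes i}$ are balanced, and by Lemma
\ref{lem:complete}(i) their norms add up to $q^i\cdot qn\alpha^2$. By writing an
integer $D$ in base $q$, we obtain the following.
\begin{quote}
$(*)$ If $0\leq D<q^u$, then $Dqn\alpha^2$ is the sum of the norms of at most
$(q-1)^2u$ balanced Hermitian matrices. The same holds for $Dqn\beta^2$.
\end{quote}
For (i), apply $(*)$ with $D=n$ to both $\alpha$ and $\beta$. For $k$ large
enough, the $(k-1)$-fold sum of the resulting matrices is defined, and it has
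norm $n^2q^k(\alpha^2+\beta^2)$. We fix this $k$.

For (ii) we may assume by symmetry that $\gamma=\pm\alpha$. If $\gamma=\alpha$,
let $f$ be flat with $n$ nonzero coefficients, all equal to $1$. If
$\gamma=-\alpha$, let $f$ be flat of size $n(n-1)$, with every $g\neq1$
occurring $n$ times. In both cases $\eps(f)\alpha=n\gamma$. The matrix
$X_1=\widehat{f\alpha}\otimes K$ has norm $qff^*\alpha^2$. By Lemma
\ref{lem:complete}(ii), there is a fixed list of balanced matrices
$\widehat{b_i\alpha}$ whose norms, together with that of $X_1$, add up to an
integer multiple of $qn\alpha^2$. For large $h$, we use $(*)$ to append at most
$2(q-1)^2(k+h+2)$ balanced matrices so that the total becomes
$n^2q^{k+h+2}(\alpha^2+\beta^2)$. The number of matrices is then bounded by a
linear function of $h$. So we can fix $h$, the same for all four $\gamma$, such
that this number is at most $2^h$.

Put $e=h+1$, and let $X$ be the $h$-fold sum, with $X_1$ in the first place. It
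has norm $n^2q^{k+2e}(\alpha^2+\beta^2)$. Since $\eps(K)=J$ and all summands
except $X_1$ are balanced, reordering the tensor factors gives
$\eps(X)=n\gamma\,P\otimes J$, where $P$ is a permutation matrix and $J$ is
indexed by $F^e$. Take $Z_\gamma=X(P^{-1}\otimes I)$. Finally, we tensor the
five matrices with identity matrices so that they have the same set $\Omega$.
\epf

\begin{proposition}\label{prop:anti}
There is an integer $a\geq 0$ such that for all sufficiently large $d$ and every
integer $c\geq q^d$, there is an anticommuting pair of $G$-matrices of order
$2^aq^dc$ and weight $n^2q^{k+2d-2}$.
\end{proposition}

\pf Let $E=F^d$, and put $\nu=n^2q^{k+2d-2}$. The functions
$v\mapsto(-1)^{\Tr\lambda(v)}$, with $\lambda$ a linear functional on $E$, form
an orthogonal basis of $\Q^E$. For a set $\Sigma$ of functionals, let
$\Pi_\Sigma$ be the orthogonal projection on the span of the corresponding
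functions. We let it act on matrices with further indices through the factor
$E$.

We first turn flat matrices into matrices over $R[\alpha,\beta]$. Let $X$ be a
flat matrix of norm $\xi\in\Q[\alpha,\beta]$, indexed by $\Omega\times F^i$ with
$i\geq0$. Let $\phi=(\phi_0,\phi_1,\dots,\phi_i)$ be linearly independent
functionals on $E$, and put
$$\Sigma(\phi)=\{a_0\phi_0+\dots+a_i\phi_i\ :\ a_0,\dots,a_i\in F,\ a_0\neq0\}.$$
Replacing each $[t]$ by the permutation matrix of translation by $t$ turns $X$
into a matrix $\widetilde X$ indexed by $\Omega\times F^{i+1}$, where the new
coordinate has number $0$. Define
$$X^\phi\big((\omega,v),(\omega',v')\big)=
\widetilde X\big((\omega,\phi(v)),(\omega',\phi(v'))\big)\qquad(v,v'\in E).$$
The entries of $X^\phi$ are in $G\alpha\cup G\beta\cup\{0\}$. With
$\eta=\frac1q\sum_t[t]$, we have $X=(1-\eta)X+\eta\,\eps(X)$, and accordingly
$X^\phi=X'+X''$. Note that $1-\eta$ acts as the projection on the functions that
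sum to zero along coordinate $0$, and that $(1-\eta)XX^*=(1-\eta)\xi I$. Since
every fibre of $\phi$ has $q^{d-i-1}$ points, it follows that
\begin{equation}\label{eq:lift}
X'=\Pi_{\Sigma(\phi)}X'\,\Pi_{\Sigma(\phi)},\qquad
X'X'^*=q^{2(d-i-1)}\xi\,\Pi_{\Sigma(\phi)}.
\end{equation}
Both for $X=Z$ (with $i=0$) and for $X=Z_\gamma$ (with $i=e$), the scalar in
\eqref{eq:lift} is $\nu(\alpha^2+\beta^2)$. In the first case $X''=O$. In the
second case $X''=\frac nq\gamma\,I\otimes J$, where now $J$ is indexed by $E$.

Next, let $S$ be the Kronecker product of
$\left[\begin{smallmatrix}\alpha&\beta\\\beta&-\alpha\end{smallmatrix}\right]$
and a real Hadamard matrix of order $q^k$. We index it by $\Z_{2q^k}$. Its
entries are $\pm\alpha$ and $\pm\beta$, and $SS^*=q^k(\alpha^2+\beta^2)I$. For
$d\geq e+2q^k$ we can choose linearly independent functionals
$\phi_1,\dots,\phi_e$ and $\psi_l$, $l\in\Z_{2q^k}$. Put
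$\phi^l=(\psi_l,\phi_1,\dots,\phi_e)$. The sets $\Sigma(\phi^l)$ are pairwise
disjoint and closed under multiplication by $F^\times$. So the remaining nonzero
functionals split into sets $\Sigma(\lambda_1),\dots,\Sigma(\lambda_s)$, where
$\Sigma(\lambda)=F^\times\lambda$ and $s<q^d\leq c$.

Let $M$ be the matrix with blocks indexed by $\Z_{2q^k}\times\Z_c$, whose block
in position $((x,y),(x',y'))$ is
$$\begin{cases}
(Z_\gamma)^{\phi^{x+x'}}\text{ with }\gamma=S_{xx'}&\text{if }y'=y,\\
Z^{\lambda_i}&\text{if }x'=x\text{ and }y'=y+i,\ 1\leq i\leq s,\\
O&\text{otherwise.}
\end{cases}$$
Consider the partition of all functionals into $\{0\}$, the sets
$\Sigma(\phi^l)$, and the sets $\Sigma(\lambda_i)$. By \eqref{eq:lift}, $M$ is
the sum of the matrices $M_\Sigma=\Pi_\Sigma M\,\Pi_\Sigma$ over the parts
$\Sigma$. If $\Sigma\neq\{0\}$, then $M_\Sigma$ has exactly one nonzero block in
each block row and block column, and so
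$M_\Sigma M_\Sigma^*=\nu(\alpha^2+\beta^2)\Pi_\Sigma$. The same equation holds
for $\Sigma=\{0\}$, because $M_{\{0\}}=\frac nq\,S\otimes I\otimes J$ and
$J=q^d\,\Pi_{\{0\}}$. Thus $MM^*=\nu(\alpha^2+\beta^2)I$.

Write $M=\alpha W+\beta W'$. Then $W$ and $W'$ are weighing matrices of weight
$\nu$ with $WW'^*+W'W^*=O$. Multiplying by $W^*$ on the left and $W$ on the
right gives $W'^*W+W^*W'=O$. So $\widehat W$ and $\widehat{W'}$ form an
anticommuting pair, and their order is $4q^k|\Omega|\,q^dc$. \epf

Note that $d$ contributes $q^{2d}$ to the weight, but only $q^d$ to the power of
two in the order if $c$ is odd. We will use this to meet the divisibility
condition in the next section.

\section{Factorizations of complete bipartite graphs}\label{sec:factor}

Let $\Delta$ be a bipartite graph with a left and a right part. A {\em
$\Delta$-factor} of a complete bipartite graph is a spanning subgraph that is a
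vertex-disjoint union of copies of $\Delta$, all with their left part on the
left.

\begin{proposition}\label{prop:factor}
Let $p$ be a prime, and let $\Delta$ be a $w$-regular bipartite graph, $w\geq1$,
with parts of size $m$. Suppose that $m$ divides $wp^b$ for some $b$. Then there
is a power $N_0$ of $p$ such that, for every multiple $N$ of $N_0$, the edges of
$K_{Nw,Nw}$ can be partitioned into $N$ $\Delta$-factors.
\end{proposition}

\pf We may assume that $m_1=wp^b\geq3m$. Let $D$ be the $m_1\times m_1$
bipartite adjacency matrix of the disjoint union of $m_1/m$ copies of $\Delta$.
Let $\mathcal D$ be the set of matrices obtained from $D$ by permuting rows and
columns.

We first cover every edge of $K_{m_1,m_1}$ equally often. Take an edge $xy$ in
one copy of $\Delta$, a left vertex $x'$ in a second copy, and a right vertex
$y'$ in a third. If $P$ and $P'$ are the matrices of the transpositions
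$(x\,x')$ and $(y\,y')$, and $e_x$ denotes a unit vector, then
$$(I-P)D(I-P')=(e_x-e_{x'})(e_y-e_{y'})^\top.$$
By symmetry, the integer span of $\mathcal D$ contains all matrices of this
form, and hence all integer matrices with zero row and column sums. One of these
is $J-p^bD$, so $J$ is in the integer span of $\mathcal D$. The sum of all
elements of $\mathcal D$ is $LJ$ for some $L>0$. Writing $\mu=uL+u'$ with
$0\leq u'<L$, we see that $\mu J$ is a nonnegative integer combination of
$\mathcal D$ for every large $\mu$. We take for $\mu$ such a power of $p$, with
$\mu\geq m_1$. This gives $\Delta$-factors $\Delta_1,\dots,\Delta_{\mu p^b}$ of
$K_{m_1,m_1}$ that cover every edge $\mu$ times.

Next, we separate the repeated edges. Choose distinct elements $t_x$ of the
field $\mathbb F_\mu$, one for each left vertex $x$. For each edge $xy$, give
the $\mu$ factors $\Delta_i$ that contain it distinct labels
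$c_i(x,y)\in\mathbb F_\mu$. Let $V$ be the space of polynomials in
$\mathbb F_\mu[T]$ of degree less than $m_1$. By interpolation, there are
$o_{i,y}\in V$ with $o_{i,y}(t_x)=c_i(x,y)$ for all edges $xy$ of $\Delta_i$.
Replace every vertex $x$ by the vertices $(x,z)$, $z\in V$. For each $i$ and
each polynomial $v$ of degree less than $m_1-1$, let $\Delta_{i,v}$ consist of
the edges from $(x,z)$ to $(y,z')$ for which
$$xy\in\Delta_i\quad\text{and}\quad z'-z=o_{i,y}+(T-t_x)v.$$
For each $z\in V$, the vertices $(x,z-(T-t_x)v)$ and $(y,z+o_{i,y})$ carry a
copy of $\Delta_i$, so $\Delta_{i,v}$ is a $\Delta$-factor. Every edge lies in
exactly one of these factors: the value of $z'-z$ at $t_x$ determines $i$, and
then division by $T-t_x$ determines $v$. This proves the result for
$N=N_0=p^b\mu^{m_1}$.

Finally, for $N=uN_0$ we replace every vertex by $u$ vertices and take the
Kronecker product of each factor with each of the $u$ cyclic permutation
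matrices. \epf

\section{Generalized Hadamard matrices}

We now put the three ingredients together.

\begin{theorem}\label{thm:main}
For every finite abelian group $G$ there are generalized Hadamard matrices over
$G$ of infinitely many orders.
\end{theorem}

\pf We may assume that $n=|G|\geq2$. Let $p$ and $Y$ be as in Section
\ref{sec:pieces}.

We first construct a sparse matrix for one piece. Take an anticommuting pair of
$G$-matrices from Proposition \ref{prop:anti}, with $c$ a power of $p$, and let
$\nu$ be its weight. Use it to form an $h$-fold sum $U_0$ of
$\widehat{z_1},\dots,\widehat{z_s}$, where the $z_i$ are as in Proposition
\ref{prop:pieces}(i) and $2^h\geq s$. By Lemma \ref{lem:sum}, $U_0U_0^*$ is a
positive rational multiple of $I$, and the nonzero entries of $U_0$ are
admissible. By induction on $h$, there are $\nu^hs$ of them in each row and
column. The order of $U_0$ is a power of two times a power of $p$.

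Apply Proposition \ref{prop:anti} once more, with $c$ a power of $p$ and a new
$d$, and let $W$ be one matrix of the pair. The power of two in its order is
$2^aq^d$, while its weight is divisible by $q^{2d}$. So for $d$ large enough,
the matrix $U=U_0\otimes W$ has order $m$ and has $w$ nonzero entries in each
row and column, where
\begin{equation}\label{eq:div}
m\text{ divides }wp^b\text{ for some }b.
\end{equation}
These entries are admissible, and $UU^*=U^*U=\kappa I$ for a positive rational
number $\kappa$.

From here on we identify an element of $R[Y]$ with its column of coefficients in
$R^Y$, and we replace the entries of matrices over $R[Y]$ by their
$|Y|\times|Y|$ multiplication matrices. Then $U$ has $m$ block rows, indexed by
$x$, and $m|Y|$ columns, indexed by $y$. The part $U_{xy}\in R^Y$ of column $y$
in block row $x$ is zero or admissible. Define a matrix $T$ with
$|Y|\times|Y|$ blocks by
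$$T_{(x,y'),(y,x')}=U_{xy}\,U_{x'y'}^*.$$
Because $\sum_{x'}U_{x'y'}^*U_{x'y''}$ equals $\kappa$ if $y'=y''$ and $0$
otherwise, and $UU^*=\kappa I$, we have $TT^*=\kappa^2I$. Let $\Delta$ be the
bipartite graph of the positions of $T$ in which both $U_{xy}$ and $U_{x'y'}$
are nonzero. It has parts of size $m^2|Y|$ and is regular with valency
$w'=w^2|Y|$. By \eqref{eq:div}, it satisfies the hypothesis of Proposition
\ref{prop:factor}.

Now let $j$ be so large that $N=(p^2+1)p^{2j}$ is a multiple of $N_0$. Partition
$K_{Nw',Nw'}$ into $\Delta$-factors $\Delta_1,\dots,\Delta_N$. Placing a copy of
$T$ on each copy of $\Delta$ in $\Delta_u$ gives a block matrix $T_u$ with
$T_uT_u^*=\kappa^2I$. Let $\Phi$ be as in Proposition \ref{prop:pieces}(ii), and
let $\Phi_1,\dots,\Phi_N$ be its block columns, each of size $N|Y|\times|Y|$.
With $\rho=p^{2j+2}$ we have
$$\Phi_u^*\Phi_u=\rho I,\qquad\Phi_u^*\Phi_{u'}=O\ \ (u\neq u'),\qquad
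\sum_u\Phi_u\Phi_u^*=\rho I.$$
Define
$$H=\sum_{u=1}^N(I\otimes\Phi_u)\,T_u\,(I\otimes\Phi_u^*).$$
Then
$$HH^*=\rho\kappa^2\sum_uI\otimes\Phi_u\Phi_u^*=\rho^2\kappa^2I.$$
Every block position is an edge of exactly one $\Delta_u$. The block of $H$ in
this position is therefore $(\Phi_uz)(\Phi_uz')^*$ for some admissible $z$ and
$z'$. By Proposition \ref{prop:pieces}(ii), all entries of the columns $\Phi_uz$
and $\Phi_uz'$ are in $G$, and hence so are all entries of $H$. Thus $H$ is a
generalized Hadamard matrix. Its order is $(Nw|Y|)^2$, and $j$ can be taken
arbitrarily large. \epf

\section{Nets and graphs with four eigenvalues}\label{sec:graphs}

Let $H$ be a generalized Hadamard matrix of order $v$ over a group of order $n$.
Replacing its entries by the permutation matrices of the regular representation
gives the incidence matrix of a symmetric net with $vn$ points and $n$ blocks in
each parallel class \cite{Drake,Jung}. The incidence graph of this net is an
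antipodal distance-regular $n$-cover of $K_{v,v}$, with intersection array
$\{v,v-1,v-v/n,1;1,v/n,v-1,v\}$ (see \cite[\S1.7]{BCN}). By Theorem
\ref{thm:main}, both objects exist for every $n\geq2$.

Let us finally return to strongly walk-regular graphs. We use the following
criterion \cite[Thm.~3.4 and Prop.~4.3]{DO}: a connected regular graph with four
distinct eigenvalues $k>\theta_1>\theta_2>\theta_3$ is strongly
$\ell$-walk-regular, for $\ell>1$, if and only if $\ell$ is odd and
\begin{equation}\label{eq:DO}
(\theta_2-\theta_3)\theta_1^\ell+(\theta_3-\theta_1)\theta_2^\ell
+(\theta_1-\theta_2)\theta_3^\ell=0.
\end{equation}

\begin{proposition}\label{prop:cover}
Let $\G$ be distance-regular with intersection array
$\{v-1,(n-1)c_2,1;1,c_2,v-1\}$, that is, an antipodal $n$-cover of $K_v$. Then
the complement of $\G$ is strongly $\ell$-walk-regular, for $\ell>1$, if and
only if $\ell$ is odd and $v=nc_2$.
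\end{proposition}

\pf The eigenvalues of $\G$ are $v-1$, $-1$, and the roots $\theta>0$ and
$\tau<-1$ of $x^2-(v-nc_2-2)x-(v-1)$ (see \cite{GH}). The complement is
connected, because $\G$ has diameter three, and its nontrivial eigenvalues are
$\theta_1=-1-\tau$, $\theta_2=0$, and $\theta_3=-1-\theta$. For odd $\ell>1$,
equation \eqref{eq:DO} reduces to $\theta_3=-\theta_1$. This means that
$\theta+\tau=-2$, or $v=nc_2$. \epf

\begin{theorem}\label{thm:graphs}
For every $n\geq2$ there are infinitely many antipodal distance-regular
$n$-covers of complete graphs whose complements are strongly
$\ell$-walk-regular for every odd $\ell>1$.
\end{theorem}

\pf We follow Klin and Pech \cite{KP}. Let $H=(h_{ij})$ be a generalized
Hadamard matrix of order $m>1$ over the cyclic group $G$ of order $n$. Define a
matrix $H'$ of order $v=m^2$ by
$$H'_{(i,a),(j,b)}=h_{aj}h_{bi}^{-1}.$$
It is Hermitian, its diagonal entries are $1$, and $HH^*=H^*H=mI$ gives
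$H'^2=vI$. So $H'$ is again a generalized Hadamard matrix. Replacing its entries
by permutation matrices gives a matrix $A+I$, where $A$ is the adjacency matrix
of an $n$-fold cover $\G$ of $K_v$, and
$$(A+I)^2=vI+\frac vn\,(J-I\otimes J_n).$$
Thus two distinct vertices in the same fibre have no common neighbors, and two
nonadjacent vertices in different fibres have $v/n$ common neighbors. Hence $\G$
is an antipodal distance-regular cover with $c_2=v/n$. Now apply Proposition
\ref{prop:cover} and Theorem \ref{thm:main}. \epf

We have made no attempt to keep the orders small, and the matrices from Theorem
\ref{thm:main} are far too large to write down. It would be interesting to know
the smallest order of a generalized Hadamard matrix over the cyclic group of
order six. We also note that Lemma \ref{lem:sum} uses commutativity in an
essential way. Whether every finite nonabelian group has a generalized Hadamard
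matrix is therefore still open.

\end{document}
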